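# Bourgain's de-randomisation holds at every energy level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that flat Laplace eigenfunctions on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ are asymptotically Gaussian at Planck scale along every sequence of eigenvalues whose multiplicity tends to infinity. This was previously known under a hypothesis on spectral correlations of all lengths, which holds for a density-one set of eigenvalues and is open in general. As a consequence, Sartori's theorems on Planck-scale mass distribution hold with their arithmetic hypothesis deleted.

## 1. Introduction

Let $\mathcal E=\{\xi\in\mathbb Z^2:|\xi|^2=E\}$ and $N=|\mathcal E|$. We consider real eigenfunctions
$$f(y)=\sum_{\xi\in\mathcal E}a_\xi e^{2\pi i\xi\cdot y},\qquad a_{-\xi}=\overline{a_\xi}.$$
A sequence of such functions is **flat** if
$$\|f\|_2=1,\qquad N\to\infty,\qquad \max_\xi|a_\xi|^2\le N^{-1+o(1)}.$$
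The last condition is assumption A2 of Sartori [S]. The phases of the coefficients are arbitrary.

Put $\mu_f=\sum|a_\xi|^2\delta_{\xi/\sqrt E}$. For a symmetric probability measure $\mu$ on the unit circle, let $\mathcal G_\mu$ be the centred stationary Gaussian field on $\mathbb R^2$ with spectral measure $\mu$. Define
$$M_f(y,r)=\frac1{\pi r^2}\int_{B(y,r)}f^2,\qquad X_R(\mu)=\frac1{\pi R^2}\int_{B(0,R)}\mathcal G_\mu^2 .$$

### Previous results

Let $\mathcal J_l$ be the number of zero-sum $2l$-tuples in $\mathcal E$. Bourgain [B] and Buckley–Wigman [BW] showed that flat eigenfunctions, seen from a random point, resemble $\mathcal G_{\mu_f}$, provided that

> **(A1)** for every $l$, $\mathcal J_l\sim(2l-1)!!\,N^l$ with a power saving.

This holds along a density-one sequence of eigenvalues [BB, B]. Ingremeau [I] deduced a form of Berry's conjecture along such a sequence. Sartori [S, Theorem 1.1] proved under (A1) that the law of $M_f(\cdot,R/\sqrt E)$ approaches that of $X_R(\mu_f)$, and classified the limits. His work followed Granville–Wigman [GW] and Wigman–Yesha [WY].

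For arbitrary $E$, (A1) is open. Cushman–Demeter–Wu [CDW] proved $\mathcal J_3\ll N^{3+\varepsilon}$. Xie–Zhang [XZ] proved $\mathcal J_3\ll N^3$, uniform $L^p$ bounds for $p<6$, and $\mathcal J_l\ll N^{2l-3-\delta}$ for $l\ge4$. They record that even $\mathcal J_l\ll N^l$ is open for every $l\ge4$. I know of no earlier limit law valid for all eigenvalues, even when $a_\xi=N^{-1/2}$.

### New results

We remove (A1) entirely.

**Theorem 1.** *Along every flat sequence, $f(y)$ converges in law to a standard Gaussian, where $y$ is uniform on $\mathbb T^2$.*

Equivalently, for each $\varepsilon>0$ there are $\delta>0$ and $N_0$ with the following property. Every normalised real eigenfunction with $N\ge N_0$ and $\max|a_\xi|^2\le N^{-1+\delta}$ is within Kolmogorov distance $\varepsilon$ of the Gaussian.

**Theorem 2.** *Take a flat sequence with $\mu_f\Rightarrow\mu$, and let $y$ be uniform on a fixed Borel set of positive measure. Then $w\mapsto f(y+w/\sqrt E)$ converges in law to $\mathcal G_\mu$ in $C^\infty(\mathbb R^2)$.*

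**Theorem 3.** *Along every flat sequence, for every $R>0$,*
$$\sup_t\Big|\operatorname{vol}\{y:M_f(y,R/\sqrt E)\le t\}-\mathbb P\big(X_R(\mu_f)\le t\big)\Big|\to0 .$$
*Suppose also that $\mu_f\Rightarrow\mu$, and let $\beta$ be the mass of the non-atomic part of $\mu$. As $E\to\infty$ and then $R\to\infty$, $M_f(\cdot,R/\sqrt E)$ converges in law to*
$$\beta+\sum_{\{\theta,-\theta\}}2\mu(\{\theta\})\,\mathcal X_\theta ,$$
*where the $\mathcal X_\theta$ are independent exponential variables of mean one, one for each antipodal pair of atoms. Its variance tends to $2\sum_\theta\mu(\{\theta\})^2$.*

The only remaining condition on the eigenvalues is $N\to\infty$. It is necessary in Theorem 1, because $|f|\le\sqrt N$. We do not prove (A1). Instead we show that all moments become Gaussian once a very small subset of the torus is discarded.

### Method

We split $f$ according to the valuations of its frequencies at Gaussian primes. An induction handles every truncated moment except the eighth when $E$ is essentially squarefree. There the extended Hamming code gives a term of exactly critical size. This term is a Gowers $U^3$ norm [G], and Sections 5 and 6 show that it is small.

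Several ingredients have precedents:

- Splitting by valuations goes back to Chang [Ch].
- The divisibility argument in Lemma 4 is in the spirit of Cilleruelo–Córdoba [CC]. Xie–Zhang [XZ] use the same Fourier projections and a related bound for residue classes.
- Lemma 5 uses the broad–narrow dichotomy of Bourgain–Guth [BG].
- Lemma 11 is a chessboard estimate, as in the theory of reflection positivity [FILS].

## 2. Cells and residue classes

Write $\tau_sg(y)=g(y+s)$, and let $\mathbb E$ denote a uniform average. A nonzero vector has at most two ordered representations as $\xi+\xi'$ with $\xi,\xi'\in\mathcal E$. This is Zygmund's observation [Z], and it gives
$$\Big\|\sum_{\xi+\xi'\ne0}c_{\xi,\xi'}e^{2\pi i(\xi+\xi')\cdot y}\Big\|_2^2\le2\sum|c_{\xi,\xi'}|^2. \tag{1}$$
In particular $\|f\|_4^4\le3\|f\|_2^4$.

Identify $\mathbb Z^2$ with $\mathbb Z[i]$. For a nonzero ideal $\mathfrak d$, let $S_{\mathfrak d}\subset\mathbb T^2$ be its annihilator, a finite group. Then $P_{\mathfrak d}=\mathbb E_{s\in S_{\mathfrak d}}\tau_s$ is the Fourier projection onto $\mathfrak d$.

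For $p\equiv1\pmod4$, write $p=\pi_p\bar\pi_p$ and let $\nu_p$ be the exponent of $p$ in $E$. For a fixed Gaussian integer $\gamma_0$, the points of $\mathcal E$ are uniquely of the form
$$\xi=i^a\gamma_0\prod_p\pi_p^{x_p}\bar\pi_p^{\nu_p-x_p},\qquad 0\le a\le3,\quad 0\le x_p\le\nu_p .$$
Thus $N=4\prod(\nu_p+1)$. We call the $x_p$ the *coordinates* of $\xi$.

In Sections 2–6 we fix an integer $\nu\ge1$, and $\mathcal P$ is a set of $m$ primes with $\nu_p=\nu$, where $m$ is large. Let $\mathcal P_0$ consist of its $m_0=\lfloor m/2000\rfloor$ smallest members.

For $U\subset\mathcal P\setminus\mathcal P_0$ and $x\in\{0,\dots,\nu\}^U$, the **cell** $\mathcal E_x$ is the set of points with coordinates $x$ on $U$. A **cell function** is a real function with spectrum in $\mathcal E_x$ and Fourier coefficients of modulus at most $|\mathcal E_x|^{-1/2}$. It has $L^2$ norm at most one, and its translates are cell functions. Functions on different cells are orthogonal.

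Let $\mathcal F(E)$ be the class of real eigenfunctions with all $|a_\xi|\le N^{-1/2}$. Each $f\in\mathcal F(E)$ decomposes into cell functions:
$$f=L^{-1/2}\sum_xf_x,\qquad L=(\nu+1)^{|U|}. \tag{2}$$
Multiplication by a nonzero Gaussian integer preserves Haar measure on $\mathbb T^2$. So each cell function has the same law as a member of $\mathcal F(E/\prod_{p\in U}p^\nu)$.

For $0\le d\le m_0$ put $\vartheta(d)=\binom{m_0}{\lfloor d/\nu\rfloor}^{-1}$.

**Lemma 4.** *Let $B\subset U$ with $|B|=d\le m_0$. Suppose that for each $p\in B$ the ideal $\mathfrak d$ is divisible by $\pi_p^{x_p+1}$ or by $\bar\pi_p^{\nu-x_p+1}$. If $g$ is a cell function on $\mathcal E_x$ and $g'$ is any cell function, then*
$$\Big\|P_{\mathfrak d}(gg')-\int gg'\Big\|_2^2\le2\vartheta(d),\qquad \mathbb E_{s\in S_{\mathfrak d}}\Big|\int g\,\tau_sg'\Big|^2\le\vartheta(d).$$

*Proof.* We show that each residue class modulo $\mathfrak d$ contains at most a proportion $\vartheta(d)$ of $\mathcal E_x$. The first estimate then follows from (1). The second follows from Parseval on $S_{\mathfrak d}$ and Cauchy–Schwarz within each class.

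Assume $d\ge1$. Fix the unit and all coordinates outside $\mathcal P_0$. Let $\xi\equiv\xi'\pmod{\mathfrak d}$ be two such points of $\mathcal E_x$, differing in $d'\ge1$ coordinates. We can write $\xi=\gamma\alpha$ and $\xi'=\gamma\bar\alpha$, where $\alpha$ is composed of primes above $\mathcal P_0$ and
$$|\alpha|\le p_*^{\nu d'/2},\qquad p_*=\max\mathcal P_0 .$$
Since $\xi-\xi'=2i\gamma\operatorname{Im}\alpha$, each $p\in B$ divides the nonzero integer $\operatorname{Im}\alpha$. Hence $p_*^d<|\alpha|$, and so $d'>2d/\nu$.

The Hamming balls of radius $\lfloor d/\nu\rfloor$ in $\{0,\dots,\nu\}^{\mathcal P_0}$ around congruent points are therefore disjoint. Each has at least $1/\vartheta(d)$ elements. ∎

## 3. Tails

A sequence of triples $(E,\mathcal P,T)$ is **admissible** if $T\to\infty$ and $\log T=o(m)$. Along such a sequence, a quantity is **negligible** if it is $O(T^{-A})$ for every $A$, uniformly in the functions and cells involved. Implied constants may depend on the sequence and on fixed parameters.

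If $d\asymp\log T$, then $\vartheta(d)$ is negligible, because $m_0/d\to\infty$.

**Lemma 5.** *Along an admissible sequence, $\operatorname{vol}\{|f|>T\}$ is negligible for $f\in\mathcal F(E)$. The same holds for cell functions with $|U|=O(\log T)$.*

*Proof.* Let $H(q)$ be the assertion that this volume is $O(T^{-q})$ for $f\in\mathcal F(E)$ along every admissible sequence. It implies the same bound for cell functions, by the remark after (2). The $L^4$ bound gives $H(4)$. We show that $H(q)$ implies $H(q+3/40)$ for $q\ge4$.

Use (2) with $n=|U|$ chosen so that $L\asymp T^{1/(2q)}$. Fix $\sigma>0$ so small that Hamming balls of radius $\sigma n$ have at most $L^{1/10}$ elements. Put $\lambda=T/(2\sqrt L)$.

The cells with $|f_x(y)|\le\lambda$ contribute at most $T/2$ to $f(y)$. So if $|f(y)|>T$, one of the following holds:

1. Some $x$ has $|f_x(y)|>TL^{2/5}/2$.
2. Two indices $x,x'$ at distance $d>\sigma n$ have $|f_x(y)|>\lambda$ and $|f_{x'}(y)|>\lambda$.

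By $H(q)$, the first event has volume $O(L^{1-2q/5}T^{-q})=O(T^{-q-3/40})$.

For the second event, put
$$\mathfrak d=\prod_{x_p<x'_p}\pi_p^{x_p+1}\prod_{x_p>x'_p}\bar\pi_p^{\nu-x_p+1}.$$
Then $\mathcal E_{x'}\subset\mathfrak d$, so the set $Y=\{|f_{x'}|>\lambda\}$ is $S_{\mathfrak d}$-invariant. By Lemma 4,
$$\operatorname{vol}\big(Y\cap\{|f_x|>\lambda\}\big)\le\lambda^{-2}\int_YP_{\mathfrak d}(f_x^2)\le\lambda^{-2}\big(\operatorname{vol}Y+\sqrt{2\vartheta(d)}\big).$$
Summing over $x,x'$ and using $H(q)$ gives $O(L^2\lambda^{-q-2})=O(T^{-q-1})$, plus a negligible term. ∎

## 4. Truncated moments

### 4.1 The estimate needed for the eighth moment

Let $\Omega=\mathbb F_2^3$. For bounded real functions $F_\omega$ on $\mathbb T^2\times\mathbb F_2^V$, define
$$\kappa_0\Big(\bigotimes_{\omega\in\Omega}F_\omega\Big)=\int\mathbb E_\phi\prod_{\omega}F_\omega(y,\phi(\omega))\,dy,$$
where $\phi$ runs over the affine maps $\Omega\to\mathbb F_2^V$. Write $\kappa_0(F)=\kappa_0(F^{\otimes\Omega})$ and $\|F(y)\|^2=\mathbb E_xF(y,x)^2$.

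Group the vertices of $\Omega$ into four parallel edges. If the $i$-th edge carries the functions $F_i,F_i'$, put
$$b^{(i)}_{h,\zeta}(y)=\mathbb E_xF_i(y,x)F_i'(y,x+h)(-1)^{\zeta\cdot x}.$$
Fourier inversion on $\mathbb F_2^V$ gives
$$\mathbb E_\phi\prod_\omega F_\omega(y,\phi(\omega))=\mathbb E_h\sum_\zeta\prod_{i=1}^4b^{(i)}_{h,\zeta}(y). \tag{3}$$
This is nonnegative when the eight functions are equal. Moreover,
$$\Big|\kappa_0\Big(\bigotimes F_\omega\Big)\Big|\le\int\prod_\omega\|F_\omega(y)\|\,dy,\qquad \Big|\kappa_0\Big(\bigotimes F_\omega\Big)\Big|\le\prod_\omega\kappa_0(F_\omega)^{1/8}. \tag{4}$$
The first bound follows from (3) by bounding two factors pointwise and applying Cauchy–Schwarz and Parseval to the other two. The second is the Gowers–Cauchy–Schwarz inequality followed by Hölder's inequality.

Now let $\nu=1$. An **array** of level $n$ and dimension $r$ is a function $F(y,x)=f_{(x,z)}(y)$ with $x\in\mathbb F_2^V$. Here $f\in\mathcal F(E)$, $V\subset U\subset\mathcal P\setminus\mathcal P_0$, $|U|=n$, $|V|=r$, and $z\in\mathbb F_2^{U\setminus V}$ is fixed.

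The function $\|F(y)\|^2$ has mean at most $1$. By (1), its variance is at most $2^{1-r}$. Hence
$$\int_{\|F(y)\|^2>2}\|F(y)\|^4\,dy\le2^{3-r}. \tag{5}$$
Put $F^\flat=F\,\mathbf 1_{\|F(y)\|^2\le2}$, so that $\kappa_0(F^\flat)\le16$. Let $K_n$ be the supremum of $\kappa_0(F^\flat)$ over arrays of level $n$ and dimension at least $n/4$.

**Proposition 6.** *There are absolute constants $c_0,n_0>0$ with the following property. If $\nu=1$ and $N=2^{m+o(m)}$, then for all large $m$ we have $K_n\le e^{-c_0n}$ whenever $n_0\le n\le m-m_0$.*

We prove this in Section 6.

### 4.2 The induction

Fix an admissible sequence and write $g^*=g\mathbf 1_{|g|\le T}$. Let $W(g_1,\dots,g_k)$ be the Gaussian moment, that is, the sum of $\prod_{\{i,j\}}\int g_ig_j$ over all pairings of $\{1,\dots,k\}$. Put
$$D(g_1,\dots,g_k)=\int g_1^*\cdots g_k^*-W(g_1,\dots,g_k).$$
For cell functions, $D=O(T^k)$.

**Proposition 7.** *Suppose that $\nu\ge2$, or that $\nu=1$ and $N=2^{m+o(m)}$. Then for each $k$, $D(f_1,\dots,f_k)$ is negligible for $f_i\in\mathcal F(E)$.*

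*Proof.* For $k\le2$, use Lemma 5 and the $L^4$ bound. Let $k\ge3$ and assume the result for smaller orders.

Fix a large $A$ and use (2) with $n=|U|=\lceil A\log T\rceil$, so that $L=T^{O(1)}$. By Lemma 5, all the truncations are inactive outside a set of negligible volume. Therefore
$$D(f_1,\dots,f_k)=L^{-k/2}\sum_{x_1,\dots,x_k}D(f_{1,x_1},\dots,f_{k,x_k})+\text{negligible}. \tag{6}$$
A cell function is $\sqrt L$ times a member of $\mathcal F(E)$. So, for the same reason, the induction hypothesis applies to cell functions.

View $(x_1,\dots,x_k)$ as a $k\times n$ matrix, called the *pattern*. A column is *frequent* if it occurs at least $\sigma n$ times. Here $\sigma>0$ is a small constant, to be chosen independently of $A$.

**Step 1: separation.** Let $g_1,\dots,g_k$ be cell functions whose pattern has a frequent nonconstant column, occurring at the set of primes $B$. Let $b$ be the smallest or the largest entry of this column, and let $I$ be the set of rows containing $b$. In these two cases take, respectively,
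$$\mathfrak d=\prod_{p\in B}\pi_p^{b+1}\qquad\text{or}\qquad\mathfrak d=\prod_{p\in B}\bar\pi_p^{\nu-b+1}.$$
For $i\notin I$, the function $g_i$ is $S_{\mathfrak d}$-invariant. For $i\in I$, Lemma 4 applies to $g_i$, and $\vartheta(|B|)$ is negligible.

Write $g_I=(g_i)_{i\in I}$ and $X=\prod_{i\in I}g_i^*$. Orthogonality gives $W(g)=W(g_I)W(g_{I^c})$. Averaging over $S_{\mathfrak d}$ and using the induction hypothesis, we obtain
$$|D(g)|\le T^k\Big\|P_{\mathfrak d}X-\int X\Big\|_1+\text{negligible}. \tag{7}$$
If $|I|=2$, the right side is negligible by Lemmas 4 and 5 and the $L^4$ bound.

For general $I$, every term of $W(g_I,\tau_sg_I)-W(g_I)^2$ has a factor $\int g_i\,\tau_sg_j$. Lemma 4 and the induction hypothesis therefore give
$$\Big\|P_{\mathfrak d}X-\int X\Big\|_2^2=\mathbb E_{s\in S_{\mathfrak d}}\int X\,\tau_sX-\Big(\int X\Big)^2=\mathbb E_sD(g_I,\tau_sg_I)+\text{negligible}. \tag{8}$$
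If $2|I|<k$, this is negligible by induction.

Thus $D(g)$ is negligible unless every frequent nonconstant column takes exactly two values, each on $k/2$ rows. When $k$ is odd or $k=4$, it is negligible unless all frequent columns are constant.

**Step 2: two columns.** Suppose two frequent columns give different balanced splittings $\{I,I^c\}$ and $\{I',I'^c\}$. Apply (7) and (8) to the first. The pattern of $(g_I,\tau_sg_I)$ has a frequent nonconstant column that splits the rows into sets of sizes $2|I\cap I'|$ and $k-2|I\cap I'|$. By Step 1, $D(g)$ is negligible unless $|I\cap I'|=k/4$.

**Step 3: counting.** Call a pattern *surviving* if Steps 1 and 2 do not eliminate it. Let $w$ be the number of splittings given by its frequent nonconstant columns. Their sign vectors are orthogonal to each other and to the constant vector, so $w\le k-1$. Also $w\le1$ if $4\nmid k$, and $w=0$ if $k$ is odd or $k=4$.

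The pattern has at most $(\nu+1)(1+\nu w)$ distinct frequent columns. Unless $(k,\nu,w)=(8,1,7)$,
$$(\nu+1)(1+\nu w)<(\nu+1)^{k/2}. \tag{9}$$
For $k\le7$ this is immediate. For $k\ge8$, use $1+\nu w\le k\nu\le\frac k4(\nu+1)^2$.

At most $(\nu+1)^k\sigma n$ positions carry non-frequent columns. For large $n$, these positions and their columns can be chosen in at most $e^{\eta n}$ ways, where $\eta\to0$ as $\sigma\to0$. If $(k,\nu)\ne(8,1)$ and $\sigma$ is small, (6) and (9) give
$$|D(f_1,\dots,f_k)|\ll T^ke^{-cn}+\text{negligible}, \tag{10}$$
with $c>0$ independent of $A$. Since $A$ is arbitrary, $D$ is negligible.

**Step 4: the case $k=8$, $\nu=1$.** The surviving patterns with $w\le6$ number $O(e^{\eta n}14^n)$.

Suppose $w=7$. The fourteen columns corresponding to the splittings, together with the two constant columns, have even weights and even pairwise intersections. They span a self-orthogonal subspace of $\mathbb F_2^8$, whose dimension is at most four. So they form a four-dimensional subspace $\mathcal C$.

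Complete the all-ones word to a basis of $\mathcal C$. The three added words define a map from the rows to $\Omega$. This map is a bijection, since each nonzero combination of the three words is balanced. It identifies $\mathcal C$ with the space of affine functions on $\Omega$.

Let $\Sigma_{\mathcal C}$ be the set of patterns whose frequent columns all lie in $\mathcal C$. A surviving pattern with $w=7$ lies in exactly one $\Sigma_{\mathcal C}$. We may therefore replace the sum in (6) by $\sum_{\mathcal C}\sum_{\Sigma_{\mathcal C}}$. This changes the right side of (6) by $O(T^8e^{\eta n}(14/16)^n)$ plus a negligible term.

Within $\Sigma_{\mathcal C}$, fix the positions and values of the columns outside $\mathcal C$. There are at most $e^{\eta n}$ choices. The remaining positions form a set $V$ with $r=|V|\ge n/2$, and their columns range freely over $\mathcal C$. The corresponding sum is $16^r$ times
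$$\mathbb E_\phi D\big((F_\omega(\cdot,\phi(\omega)))_{\omega\in\Omega}\big),$$
where the $F_\omega$ are arrays of level $n$ and dimension $r$.

The Gaussian moment vanishes when $\phi$ is injective, so it contributes $O(2^{-r})$ to this average. By (5) and Lemma 5, the rest equals $\kappa_0(\bigotimes F_\omega^\flat)+O(T^82^{-r})$, up to a negligible term. By (4) and Proposition 6, $|\kappa_0(\bigotimes F^\flat_\omega)|\le e^{-c_0n}$. So (10) holds again for small $\sigma$. ∎

## 5. An inequality for the $U^3$ form

Let $\mathcal B$ be the space of bounded real measurable functions on $\mathbb T^2\times\mathbb F_2^V$. Translations act on the first variable. For $p\equiv1\pmod 4$ put
$$\Pi_{p,0}=\sqrt2\,P_{\bar\pi_p}(1-P_{\pi_p}),\qquad\Pi_{p,1}=\sqrt2\,P_{\pi_p}(1-P_{\bar\pi_p}).$$
Say that $F\in\mathcal B$ is **split at $p$** if $F=(\Pi_{p,0}F+\Pi_{p,1}F)/\sqrt2$.

For a finite set $J$ of such primes, write $\Pi_z=\prod_{p\in J}\Pi_{p,z_p}$ for $z\in\mathbb F_2^J$, and $P_J=\prod_{p\in J}P_{(p)}$. Given $\rho\ge1$, define
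$$\Psi_J(F)=\int\mathbb E_h\sum_\zeta\Big(\sum_{A\subset J}\rho^{|A|}P_J\big[(P_Ab_{h,\zeta})^2\big]\Big)^2dy,$$
where $b_{h,\zeta}(y)=\mathbb E_xF(y,x)F(y,x+h)(-1)^{\zeta\cdot x}$.

**Proposition 8.** *There is an absolute constant $\rho\ge1$ with the following property. If $F\in\mathcal B$ is split at every $p\in J$, then*
$$\kappa_0(F)\le\mathbb E_{J=J_1\sqcup J_2\sqcup J_3}\ \mathbb E_{z\in\mathbb F_2^{J_2\cup J_3}}\ \Psi_{J_3}(F_z).$$
*The first average is over all $3^{|J|}$ ordered partitions, and $F_z$ is the function on $\mathbb T^2\times\mathbb F_2^{V\sqcup J_1}$ given by $F_z(y,x,x')=\Pi_{(x',z)}F(y,x)$.*

The leading constant is exactly one. This is what allows the inequality to be used for a positive proportion of the primes of $E$.

### 5.1 Cube forms and weights

A *plane* is a two-dimensional linear subspace $I\subset\Omega$. If $X$ is a tensor with slots indexed by $I$, and $t\in\Omega$, let $X^t$ be obtained by moving each slot $\omega$ to $\omega+t$.

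A **cube form** is a linear functional $\kappa$ on the algebraic tensor product $\mathcal B^{\otimes\Omega}$ with three properties:

- it is invariant under simultaneous translation by $\mathbb T^2$;
- it is invariant under affine permutations of $\Omega$;
- $\kappa(X\otimes X^t)\ge0$ for every plane $I$, every $t\notin I$ and every $X\in\mathcal B^{\otimes I}$.

Thus $\langle X,Y\rangle=\kappa(X\otimes Y^t)$ is a positive semidefinite inner product. We abbreviate $\kappa(F^{\otimes\Omega})$ to $\kappa(F)$. The form $\kappa_0$ is a cube form: given the linear part of $\phi$ on $I$, the restrictions of $\phi$ to the two cosets of $I$ are independent and identically distributed.

Let $\mathcal A$ be the commutative algebra of finite real combinations of translations. A **weight** is an element $\mathbf w\in\mathcal A^{\otimes\Omega}$. It is **$(I,t)$-positive** if it is a finite sum of terms $A\otimes A^t$ with $A\in\mathcal A^{\otimes I}$. If $\mathbf w$ is affine-invariant and positive for one pair $(I,t)$, then it is positive for all pairs. In that case $\kappa\circ\mathbf w$ is a cube form whenever $\kappa$ is.

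Fix $p$ and drop it from the notation. Define
$$\mathbf q=\mathbb E_{\ell}\bigotimes_\omega\Pi_{\ell(\omega)},\qquad\mathbf z=\mathbb E_{b\in\mathbb F_2}\Pi_b^{\otimes\Omega},$$
where $\ell$ runs over the affine functions $\Omega\to\mathbb F_2$.

A *flag* is a pair $(h,I)$, where $I$ is a plane and $0\ne h\in I$. Each coset of $I$ consists of two edges in direction $h$. Listing its slots edge by edge, put
$$\mathbf v_b=\mathbb E_s(\tau_s\Pi_b)^{\otimes4}+\rho\,\mathbb E_{s,s'}(\tau_s\Pi_b)^{\otimes2}\otimes(\tau_{s'}\Pi_b)^{\otimes2},\qquad\mathbf v=\mathbb E_b\mathbf v_b,$$
with $s,s'\in S_{(p)}$. Let $\mathbf w_{h,I}=\mathbf v\otimes\mathbf v$, with one factor on each coset of $I$.

This weight is invariant under translations of $\Omega$. Linear automorphisms of $\Omega$ permute these weights as they permute the flags. Let $\bar{\mathbf w}$ be their average over all flags.

**Lemma 9.** *(a) Let $I_0$ be a plane. The weight $\mathbf w_{h,I}$ is $(I_0,t)$-positive for the following choice of $t$:*

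- *$t=h$, if $h\notin I_0$;*
- *any $t\in I\setminus I_0$, if $h\in I_0$ and $I\ne I_0$;*
- *any $t\notin I_0$, if $I=I_0$.*

*(b) Composition with $\mathbf q$, $\mathbf z$ or $\bar{\mathbf w}$ preserves cube forms.*

*Proof.* (a) In the first case, each elementary term has equal entries at $\omega$ and $\omega+h$. In the second case, translation by $t$ exchanges the two edges in each coset of $I$. Across these two edges, $\mathbf v$ is a positive combination of tensor squares. The third case is immediate.

(b) All three weights are affine-invariant, and $\mathbf z$ is clearly positive. For $\mathbf q$, condition on the linear part of $\ell$ on $I_0$.

For $\bar{\mathbf w}$, average a term $A\otimes A^t$ from (a) over the four linear automorphisms fixing $I_0$ pointwise, and then over translations by $I_0$. The result is $\bar A\otimes\bar A^{t_0}$, where $\bar A=\mathbb E_{a\in I_0}A^a$ and $t_0\notin I_0$ is arbitrary. These averages fix $\bar{\mathbf w}$, so it is $(I_0,t_0)$-positive. ∎

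### 5.2 One prime

**Lemma 10.** *If $\rho$ is a sufficiently large absolute constant, then for every cube form $\kappa$ and every $F$ split at $p$,*
$$\kappa(F)\le\tfrac13\,\big(\kappa\circ(\mathbf q+\mathbf z+\bar{\mathbf w})\big)(F).$$

*Proof.* Put $G=\Pi_0F$ and $H=\Pi_1F$. In this proof all products are tensor products, and consecutive pairs of slots form four parallel edges. Any permutation of these edges is an affine map, since every permutation of $\mathbb F_2^2$ is affine.

Let $P$ average a tensor over simultaneous translation by $S_{(p)}=S_\pi\oplus S_{\bar\pi}$. It is a self-adjoint projection for $\langle\cdot,\cdot\rangle$. The group $S_\pi$ fixes $H$ and averages $G$ to zero, and $S_{\bar\pi}$ does the reverse. So $P$ averages the $G$-slots and the $H$-slots independently.

Define
$$\Gamma_G=P(G^2),\quad\Gamma_H=P(H^2),\quad X=\tfrac12(PG^4+PH^4),\quad Y=\tfrac12(\Gamma_G^2+\Gamma_H^2),$$
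$$Z=\tfrac12(\|G^4\|^2+\|H^4\|^2),\qquad\Delta=Z-\|X\|^2,\qquad\alpha=\langle X,Y\rangle .$$
By convexity,
$$\|G^4-PG^4\|^2+\|H^4-PH^4\|^2\le2\Delta. \tag{11}$$
For $a,b\in\{G,H\}$, permuting edges gives
$$\|\Gamma_ab^2\|^2=\langle\Gamma_a^2,b^4\rangle=\langle\Gamma_a^2,Pb^4\rangle .$$
These four nonnegative numbers sum to $4\alpha$. Hence
$$\|\Gamma_ab^2\|^2\le4\alpha. \tag{12}$$

The affine group of $\Omega$ is 3-transitive. On four-element sets it has two orbits: the 14 affine planes and the 56 other sets. For $j\ne4$, let $k_j$ be the value of $\kappa$ on a tensor with $j$ entries $G$ and $8-j$ entries $H$. Let $k_4$ and $k_4'$ be the values for the two orbits, in that order.

Averaging gives $k_1=k_7=0$. Therefore
$$\kappa(F)=Q+\frac{28(k_2+k_6)+56(k_3+k_5+k_4')}{16},\qquad Q=\frac{2Z+14k_4}{16}. \tag{13}$$

Averaging and permuting edges, we find
$$k_2=\langle\Gamma_GH^2,H^4\rangle=\langle\Gamma_GH^2,\Gamma_HH^2\rangle+\langle\Gamma_GH^2,H^4-PH^4\rangle .$$
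By (11) and (12), $k_2\le\beta:=4\alpha+\sqrt{8\alpha\Delta}$. Similarly $k_6\le\beta$.

Since $k_2=\|GH^3\|^2$ and $k_6=\|G^3H\|^2$, we get
$$k_4'=\langle G^3H,GH^3\rangle\le\beta .$$
Since $P(G^3H)=0$, we also get
$$k_3=\langle G^3H,H^4-PH^4\rangle\le\sqrt{2\beta\Delta},$$
and the same bound holds for $k_5$.

By Young's inequality, (13) now gives, for a large absolute $\rho$,
$$\kappa(F)\le Q+7\beta+7\sqrt{2\beta\Delta}\le Q+\tfrac14\Delta+\tfrac23\rho\alpha .$$
Finally, $k_4=\langle PG^4,PH^4\rangle\le\|X\|^2$, so $Q\le\|X\|^2+\Delta/8$. Applying this to two thirds of $Q$ yields
$$\kappa(F)\le\tfrac13\big(Q+Z+\|X\|^2+2\rho\alpha\big)\le\tfrac13\big(Q+Z+\|X+\rho Y\|^2\big).$$
The last three terms are $(\kappa\circ\mathbf q)(F)$, $(\kappa\circ\mathbf z)(F)$ and $(\kappa\circ\bar{\mathbf w})(F)$. ∎

### 5.3 Many primes

**Lemma 11.** *Fix a cube form $\kappa$, a function $F\in\mathcal B$ and a finite set of primes. Among all assignments of flags $(h_p,I_p)$ to these primes, the quantity $(\kappa\circ\prod_p\mathbf w_{p,h_p,I_p})(F)$ is maximised when all the flags are equal.*

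*Proof.* Fix a plane $I_0$ and $t_0\notin I_0$. By Lemma 9(a), write the weight at $p$ as $\sum_iA_{p,i}\otimes A_{p,i}^{t_p}$, choosing the same $t_p$ for equal flags. Expand the product over $p$ and apply $\langle X,Y\rangle\le\frac12(\|X\|^2+\|Y\|^2)$ for the pair $(I_0,t_0)$.

In the first resulting sum, the weight at $p$ has become $\sum_iA_{p,i}\otimes A_{p,i}^{t_0}$. This is the weight of a new flag, namely the image of the old flag under the linear map that fixes $I_0$ pointwise and sends $t_p$ to $t_0$. In the second sum we get the translate of this weight by $t_p+t_0$, which is the same weight. So changing all the flags in this way does not decrease the quantity.

Equal flags stay equal, and any two flags can be merged in at most two such moves:

- If $I\ne I'$, take $I_0$ to be the third plane containing $I\cap I'$. Both planes become $\operatorname{span}(I\cap I',t_0)$.
- If $I=I'$ and $h\ne h'$, take $I_0$ with $I_0\cap I=\{0,h+h'\}$. Both flags become $(t_0,\operatorname{span}(h+h',t_0))$.

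Repeating these moves makes all flags equal. By affine invariance, the choice of common flag is immaterial. ∎

*Proof of Proposition 8.* Apply Lemma 10 to the primes of $J$ one at a time, as Lemma 9(b) permits. This gives
$$\kappa_0(F)\le\mathbb E_{J_1,J_2,J_3}\Big(\kappa\circ\prod_{p\in J_3}\bar{\mathbf w}_p\Big)(F),\qquad\kappa=\kappa_0\circ\prod_{p\in J_1}\mathbf q_p\prod_{p\in J_2}\mathbf z_p .$$
By Lemma 11 and convexity, each term is at most
$$\Big\|\prod_{p\in J_3}\mathbf v_p\,F^{\otimes4}\Big\|^2\le\mathbb E_{b\in\mathbb F_2^{J_3}}\Big\|\prod_{p\in J_3}\mathbf v_{p,b_p}F^{\otimes4}\Big\|^2,$$
where the norm is that of $\kappa$.

The weights $\mathbf q_p$ extend $\phi$ to a uniform affine map into $\mathbb F_2^{V\sqcup J_1}$. The weights $\mathbf z_p$ and the average over $b$ give the average over $z$. Expand $\prod\mathbf v_{p,b_p}$, and let $A$ be the set of primes at which the term containing $\rho$ is chosen. In formula (3), each coset of the plane then contributes $\sum_A\rho^{|A|}P_{J_3}[(P_Ab_{h,\zeta})^2]$. The result is $\mathbb E_z\Psi_{J_3}(F_z)$. ∎

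## 6. Proof of Proposition 6

Throughout this section $\nu=1$, $\Lambda=(1+\rho)^2$, and $C$ denotes absolute constants. We argue by downward induction on the level.

### 6.1 Deep levels

Let $F$ have level $n\ge0.999m$ and dimension $r\ge n/4$. Each cell has $N_1=N/2^n$ points. The cell $\mathcal E_{(x,z)}$ is obtained from $\mathcal E_{(0,z)}$ by multiplying by $\prod_{p\in V}(\pi_p/\bar\pi_p)^{x_p}$. Expanding in Fourier series,
$$\kappa_0(F^\flat)\le\kappa_0(F)\le N_1^4\max_{\gamma_\omega\ne0}\mathbb P_\phi\Big(\sum_\omega\gamma_\omega\prod_{p\in V}(\pi_p/\bar\pi_p)^{\phi_p(\omega)}=0\Big).$$
Here the $\phi_p$ are independent uniform affine functions on $\Omega$, with values in $\{0,1\}$.

Choose disjoint sets $V_1,V_2,V_3\subset V$ of size $\lfloor r/3\rfloor$. Let $A_i$ be the set of $p\in V_i$ for which $\phi_p$ is either $0$ or the coordinate function $\omega_i$. Condition on the sets $A_i$ and on all the other $\phi_p$.

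The sum becomes $\sum_\omega c_\omega Z_1^{\omega_1}Z_2^{\omega_2}Z_3^{\omega_3}$ with all $c_\omega\ne0$. The $Z_i$ are independent. By unique factorisation, $Z_i$ is uniform on $2^{|A_i|}$ distinct values. A nonzero multilinear polynomial in such variables vanishes with probability at most $\sum_i2^{-|A_i|}$.

Each $p\in V_i$ lies in $A_i$ with probability $1/8$, independently. Since $N_1\le2^{0.001m+o(m)}$, we conclude that for large $m$,
$$K_n\le3N_1^4(15/16)^{\lfloor n/12\rfloor}\le e^{-m/500}\qquad(0.999m\le n\le m-m_0). \tag{14}$$

### 6.2 From level $n+j$ to level $n$

Let $F$ have level $n$ and dimension $r\ge n/4$. Choose $J\subset\mathcal P\setminus(\mathcal P_0\cup U)$ with $1\le j=|J|\le m_0$. Then $F$ is split at every $p\in J$. The functions $F_z$ of Proposition 8 are arrays of level $n+j$ and dimension $r+|J_1|$.

We first claim that
$$\kappa_0(F^\flat)\le\mathbb E_{J_1,J_2,J_3}\mathbb E_z\Psi_{J_3}\big((F_z)^\flat\big)+C^j2^{-r/2}. \tag{15}$$
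To see this, apply Proposition 8 to
$$\tilde F=\prod_{p\in J}\frac{\Pi_{p,0}+\Pi_{p,1}}{\sqrt2}\,F^\flat .$$
The operator here is a Fourier projection that fixes $F$, and its range consists of split functions.

By (5), $\tilde F$ is within $C^j2^{-r/2}$ of $F^\flat$ in $L^2$. Likewise $\tilde F_z$ is within $C^j2^{-r/2}$ of $(F_z)^\flat$. For every $y$, all four functions have $L^2$ norm in $x$ at most $C^j$. Finally, $\Psi_{J_3}$ is a combination of values of $\kappa_0$ on translates, with total coefficient at most $\Lambda^j$. Replacing one factor at a time and using the first bound in (4) proves (15).

Now fix $F'=F_z$, and let $b=b_{h,\zeta}$ be formed from $F'^\flat$. Then $|b|\le2$. For $B\subset J_3$, let $b^B$ be the part of $b$ whose frequencies are divisible by all the rational primes in $B$ and by no other prime of $J_3$. Put $\varpi_B=P_{J_3}[(b^B)^2]\ge0$.

We have $P_{J_3}(b^Bb^{B'})=0$ for $B\ne B'$, and $P_Ab=\sum_{B\supset A}b^B$. Consequently
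$$\sum_B\varpi_B=P_{J_3}(b^2)\le4,\qquad\sum_A\rho^{|A|}P_{J_3}[(P_Ab)^2]=\sum_B(1+\rho)^{|B|}\varpi_B .$$
By Cauchy–Schwarz, for any real $d\ge0$ the square of the last sum is at most
$$\Big(\sum_B\varpi_B\Big)\sum_B\Lambda^{|B|}\varpi_B\le\Lambda^d\big(P_{J_3}(b^2)\big)^2+4\sum_{|B|>d}\Lambda^{|B|}\varpi_B .$$
Integrating, and using Jensen's inequality and (3), gives
$$\Psi_{J_3}(F'^\flat)\le\Lambda^d\kappa_0(F'^\flat)+4\sum_{|B|>d}\Lambda^{|B|}\,\mathbb E_h\sum_\zeta\|P_Bb_{h,\zeta}\|_2^2. \tag{16}$$
By Parseval in $\zeta$, followed by (5) and Lemma 4,
$$\mathbb E_h\sum_\zeta\|P_Bb_{h,\zeta}\|_2^2=\mathbb E_{x,x'}\big\|P_B\big(F'^\flat(\cdot,x)F'^\flat(\cdot,x')\big)\big\|_2^2\le C\big(\vartheta(|B|)+2^{-r}\big). \tag{17}$$
The term $2^{-r}$ accounts for removing the truncation and for the diagonal $x=x'$.

Suppose $j\le\Lambda^{-t-1}m_0$, where $t\ge1$. Since $\binom ji\vartheta(i)\le(j/m_0)^i$, we have
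$$\sum_{|B|>d}\Lambda^{|B|}\vartheta(|B|)\le2\Lambda^{-td}.$$
By Hoeffding's inequality, $|J_1|\ge j/4$ except with probability $e^{-j/72}$. Combining (15)–(17),
$$K_n\le\Lambda^d\big(K_{n+j}+16e^{-j/72}\big)+C\Lambda^{-td}+C^j2^{-n/8}.$$
There is an absolute $c_1>0$ such that the last term is at most $e^{-j/72}$ whenever $j\le c_1n$.

Put $\epsilon=K_{n+j}+e^{-j/72}$. If $\epsilon\le1$, choose $d$ so that $\Lambda^d=\epsilon^{-1/(t+1)}$. If $\epsilon>1$, use $K_n\le16$. In both cases,
$$K_n\le C\big(K_{n+j}+e^{-j/72}\big)^{t/(t+1)}, \tag{18}$$
provided $1\le j\le\min(c_1n,\ \Lambda^{-t-1}m_0,\ m-m_0-n)$.

### 6.3 Iteration

Fix $t$ so that $\gamma:=\frac t{t+1}(1+c_1/2)>1$, and put $\epsilon_0=\Lambda^{-t-1}/4000$. For $n<0.999m$, use (18) with $j=\lfloor\min(c_1n,\epsilon_0m)\rfloor$.

If $n\ge\epsilon_0m/c_1$, a bounded number of steps reaches the range of (14). So $K_n\le e^{-c_2m}$ for large $m$, with an absolute $c_2\in(0,1/500]$.

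Choose $0<c_0\le c_2$ with $c_0(1+c_1/2)\le c_1/144$. For the remaining $n\ge n_0$ we have $j\ge c_1n/2$. Downward induction and (18) give
$$K_n\le2Ce^{-\gamma c_0n}\le e^{-c_0n},$$
provided $n_0$ is a sufficiently large absolute constant. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

Put $u=N\max|a_\xi|^2=N^{o(1)}$. Let $m_\nu$ be the number of primes $p\equiv1\pmod4$ with $\nu_p=\nu$. It suffices to treat a subsequence along which $m_\nu/\log N\to\lambda_\nu$ for every $\nu\ge1$.

**Case 1: $\lambda_\nu>0$ for some $\nu\ge2$, or $\lambda_1\log2=1$.** Let $\mathcal P$ consist of all the primes with the relevant exponent, and take $T=\max(u,m)$. The sequence is admissible, and Proposition 7 applies to $g=f/\sqrt u\in\mathcal F(E)$.

Since $u\le T$, every moment of $\sqrt u\,g^*$ converges to the corresponding standard Gaussian moment. By Lemma 5, $\sqrt u\,g^*=f$ outside a set of volume $o(1)$. The method of moments gives the result.

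**Case 2: otherwise.** By a diagonal argument, there is $\nu_*\to\infty$ such that
$$\sum_{\nu_p\ge\nu_*}\log(\nu_p+1)\gg\log N.$$
Choose $\xi\in\mathcal E$ with probability $|a_\xi|^2$. Its Shannon entropy is at least $\log(N/u)$. Let $H_p$ be the entropy of its coordinate $x_p$. Subadditivity gives
$$\sum_p\big(\log(\nu_p+1)-H_p\big)\le\log u=o(\log N).$$
So some prime $p$ with $\nu_p\to\infty$ has $H_p\sim\log(\nu_p+1)$.

Let $g_b$ be the part of $f$ with $x_p=b$, and put $\epsilon=\max_b\|g_b\|_2^2$. Since $H_p\le\log2+(1-\epsilon)\log(\nu_p+1)$, we have $\epsilon\to0$.

The operator $P_{\pi_p^b}$ is a conditional expectation, and $P_{\pi_p^b}f=\sum_{b'\ge b}g_{b'}$. Hence $g_{\nu_p},\dots,g_0$ are martingale differences. By (1),
$$\int\max_bg_b^4\le3\sum_b\|g_b\|_2^4\le3\epsilon,\qquad\Big\|\sum_bg_b^2-1\Big\|_2^2\le2\epsilon .$$
McLeish's theorem [M, Theorem 2.3] says that a martingale difference array has asymptotically standard Gaussian sums if its largest term tends to zero in $L^2$ and its sum of squares tends to one in probability. This completes the proof. ∎

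### Proof of Theorem 2

Let $g$ be a real linear combination, with fixed coefficients, of a fixed number of translates of $f$. The translations may vary along the sequence. On any subsequence where $\|g\|_2$ is bounded below, $g/\|g\|_2$ is flat. So Theorem 1 gives
$$\int e^{ig}=e^{-\|g\|_2^2/2}+o(1), \tag{19}$$
uniformly in the translations.

Take $g(y)=\sum_jc_jf(y+w_j/\sqrt E)$. Then $\|g\|_2^2$ tends to the variance of $\sum_j c_j\mathcal G_\mu(w_j)$. This proves convergence of the finite-dimensional laws when $y$ is uniform on $\mathbb T^2$.

To restrict $y$ to a set $Y$, put $\psi=e^{ig}$. We have
$$\int|\langle\tau_sg,g\rangle|^2\,ds=\sum_\xi|\hat g(\xi)|^4\to0 .$$
Applying (19) to $\tau_sg-g$ therefore gives
$$\sum_{\eta\in\mathbb Z^2}|\hat\psi(\eta)|^4=\int\Big|\int e^{i(\tau_sg-g)}\Big|^2ds=e^{-2\|g\|_2^2}+o(1)=|\hat\psi(0)|^4+o(1).$$
Thus $\hat\psi(\eta)\to0$ for $\eta\ne0$. Approximating $\mathbf 1_Y$ in $L^2$ by trigonometric polynomials shows that the average of $\psi$ over $Y$ is $\hat\psi(0)+o(1)$.

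Finally, on each ball the rescaled fields have uniformly bounded expected squared Sobolev norms of every order. Sobolev embedding gives tightness in $C^\infty(\mathbb R^2)$. ∎

### Proof of Theorem 3

Pass to a subsequence with $\mu_f\Rightarrow\mu$. By Theorem 2, $M_f(\cdot,R/\sqrt E)\to X_R(\mu)$ in law. Convergence of covariances and the same tightness bound give $X_R(\mu_f)\to X_R(\mu)$ in law.

The variable $X_R(\mu)$ is a nonzero positive combination of squares of independent Gaussians, so its law has no atoms. Both distribution functions therefore converge uniformly. This proves the first assertion.

Let $\varphi$ be the Fourier transform of the normalised indicator of the unit disc. Counting the representations $\xi+\xi'$ as in (1) gives
$$\operatorname{Var}M_f(\cdot,R/\sqrt E)=2\iint\varphi(R(\theta-\theta'))^2\,d\mu_f(\theta)\,d\mu_f(\theta')+O(\max|a_\xi|^2).$$
As $E\to\infty$, this tends to $\operatorname{Var}X_R(\mu)$. As $R\to\infty$, that variance tends to $2\sum_\theta\mu(\{\theta\})^2$.

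The limit of $X_R(\mu)$ was found in [S], and we include a short proof. Let $Z_\theta$ be the complex Gaussian amplitude of $\mathcal G_\mu$ at the atom $\theta$. The conditional expectation of $X_R(\mu)$ given all the moduli $|Z_\theta|$ is
$$X_\infty=\beta+\sum_\theta|Z_\theta|^2 .$$
This variable has the stated law, and its variance is $2\sum_\theta\mu(\{\theta\})^2$. Hence
$$\|X_R(\mu)-X_\infty\|_2^2=\operatorname{Var}X_R(\mu)-\operatorname{Var}X_\infty\to0. \qquad∎$$

## References

- **[B]** J. Bourgain, *On toral eigenfunctions and the random wave model*, Israel J. Math. 201 (2014).
- **[BB]** E. Bombieri and J. Bourgain, *A problem on sums of two squares*, IMRN 2015, 3343–3407.
- **[BG]** J. Bourgain and L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, GAFA 21 (2011).
- **[BW]** J. Buckley and I. Wigman, *On the number of nodal domains of toral eigenfunctions*, Ann. Henri Poincaré 17 (2016).
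- **[CC]** J. Cilleruelo and A. Córdoba, *Trigonometric polynomials and lattice points*, Proc. Amer. Math. Soc. 115 (1992).
- **[CDW]** A. Cushman, C. Demeter and S. Wu, *Near optimal three-fold additive energy bound for points on convex curves*, arXiv:2608.12316.
- **[Ch]** M.-C. Chang, *The Erdős–Szemerédi problem on sum set and product set*, Ann. of Math. 157 (2003).
- **[FILS]** J. Fröhlich, R. Israel, E. Lieb and B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978).
- **[G]** W. T. Gowers, *A new proof of Szemerédi's theorem*, GAFA 11 (2001).
- **[GW]** A. Granville and I. Wigman, *Planck-scale mass equidistribution of toral Laplace eigenfunctions*, Comm. Math. Phys. 355 (2017).
- **[I]** M. Ingremeau, *Local weak limits of Laplace eigenfunctions*, arXiv:1712.03431.
- **[M]** D. L. McLeish, *Dependent central limit theorems and invariance principles*, Ann. Probab. 2 (1974).
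- **[S]** A. Sartori, *Mass distribution for toral eigenfunctions via Bourgain's de-randomisation*, arXiv:1812.00962.
- **[WY]** I. Wigman and N. Yesha, *CLT for Planck scale mass distribution of toral Laplace eigenfunctions*, arXiv:1712.03318.
- **[XZ]** G. Xie and C. Zhang, *Sharp bounds for toral eigenfunctions and threefold additive energy on circles*, arXiv:2610.37423.
- **[Z]** A. Zygmund, *On Fourier coefficients and transforms of functions of two variables*, Studia Math. 50 (1974).
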